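\documentclass[12pt,twoside]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gradient}{grad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\W}{\mathcal{W}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\CP}{\mathbf{CP}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{The spectrum of the Weyl Hessian at the Page and Chen--LeBrun--Weber metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Page and Chen--LeBrun--Weber metrics are the only compact four-dimensional Einstein metrics that are Hermitian but not K\"ahler. They are expected to minimize the Weyl functional $\W$, and LeBrun proved this among toric conformal classes of symplectic type. We show that both are strict local minimizers without any symmetry assumption, and that both are isolated among Bach-flat metrics. We follow the strategy of McCann and Seis \cite{MS}: expressing $\W$ through the squared gradient of the Einstein--Hilbert action shows that its Hessian is $(\Delta_L-2\lambda)(\Delta_L-\frac43\lambda)$, where $\Delta_L$ is the Lichnerowicz Laplacian and $\lambda$ is the Einstein constant. We then prove that exactly $b_-$ transverse traceless eigenvalues of $\Delta_L$ lie below $\frac43\lambda$ and that all others exceed $2\lambda$. This also determines the number of unstable modes of the Einstein--Hilbert action: one for the Page metric and two for the Chen--LeBrun--Weber metric.
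\end{abstract}

\section{Introduction}

\subsection{Motivation}

This paper concerns the Weyl functional
\[
\W(h)=\int_M |W_h|^2\,dv_h
\]
of a Riemannian metric $h$ on a closed oriented four-manifold $M$. Here $W_h$ is the Weyl tensor and $|W|^2=W_{abcd}W^{abcd}$. The functional depends only on the conformal class of $h$. Its critical points solve a system of fourth order and are called Bach-flat. Every Einstein metric is Bach-flat, and it is a basic problem to decide which of them are minimizers.

\medskip

The main test cases are the del Pezzo surfaces, each of which carries a Hermitian Einstein metric with positive Einstein constant. By a theorem of {\sc LeBrun} \cite{L12}, a Hermitian Einstein metric on a compact complex surface is K\"ahler, with two exceptions up to scaling and isometry. These are the metric of {\sc Page} \cite{Page} on $\CP^2\#\overline{\CP}{}^2$ and the metric of {\sc Chen, LeBrun \& Weber} \cite{CLW} on $\CP^2\#2\overline{\CP}{}^2$. No closed formula is known for the second.

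\medskip

Following {\sc Kobayashi} \cite{Kob} for $S^2\times S^2$ and {\sc LeBrun} \cite{L15} in general, one expects the Hermitian Einstein metrics on del Pezzo surfaces to minimize $\W$. {\sc Gursky} \cite{Gur} proved that a K\"ahler--Einstein metric of positive scalar curvature minimizes $\W$ among all conformal classes of positive Yamabe constant. Since these classes form an open set, such a metric is a local minimizer. The two exceptional metrics do not attain Gursky's lower bound. For them, {\sc LeBrun} \cite{L15} proved minimality among conformal classes that are invariant under the two-torus action and have a nowhere vanishing self-dual harmonic form. To our knowledge, even the sign of the second variation was unknown once the symmetry is dropped.

\medskip

A related problem of second order asks for the number of unstable transverse traceless modes of these metrics. {\sc Young} \cite{Young} found one such mode for the Page metric numerically, and the computations of {\sc Hall, Haslhofer \& Siepmann} \cite{HHS} indicated that both metrics are unstable. {\sc Biquard \& Ozuche} \cite{BO} proved the instability, by constructing destabilizing tensors from anti-self-dual harmonic forms. We are not aware of an earlier proof that there are no further unstable modes.

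\medskip

We solve both problems. The link between them is the idea of {\sc McCann \& Seis} \cite{MS}. They use an identity expressing a generalized Fisher information through the squared gradient of an entropy. At a common critical point, the fourth-order Hessian then becomes a quadratic polynomial in the second-order one, and so it is diagonalized by the spectrum of the latter. In our setting the Gauss--Bonnet formula supplies such an identity, with the Einstein--Hilbert action as the entropy. The resulting factorization is classical \cite{Kob,GV}. Unlike in \cite{MS}, however, the second-order spectrum is not known explicitly, and it enters the interval between the two roots of the polynomial unless something prevents it. We exclude this by counting eigenvalues from both sides. The upper count is the main new step. It rests on an exact weighted Bochner formula and needs no explicit knowledge of the metric.

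\medskip

Our minimality result is local. It does not decide whether the two metrics are absolute minimizers of $\W$.

\medskip

Subsection \ref{S:res} recalls the K\"ahler metric conformal to $h$. Subsections \ref{S:grad}--\ref{S:lin} derive the factorization of the Hessian. The results are stated in Subsection \ref{S:main}, the two eigenvalue counts occupy Subsections \ref{S:gauge}--\ref{S:upper}, and Subsection \ref{S:proof} completes the proofs. An appendix contains the computations on the K\"ahler surface.

\subsection{Conformal rescaling}\label{S:res}

From now on $(M,J)$ is the blow-up of $\CP^2$ at one or two points, with its complex orientation, and $h$ is the Page or the Chen--LeBrun--Weber metric. Thus $b_-=b_-(M)$ equals $1$ or $2$, and $\Ric_h=\lambda h$ with $\lambda>0$. We use the following description of $h$ \cite{Der,CLW,L12}: there is a K\"ahler metric $g$ on $(M,J)$, with scalar curvature $f>0$, such that
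\[
h=f^{-2}g .
\]
We write $\omega=g(J\cdot,\cdot)$, and a subscript $0$ denotes the trace-free part of a tensor. Every metric $\tilde g$ satisfies
\begin{equation}\label{conf}
\Ric_0(f^{-2}\tilde g)=\left(\Ric_{\tilde g}+2f^{-1}\nabla_{\tilde g}^2f\right)_0 .
\end{equation}
Since $h$ is Einstein, it follows that
\begin{equation}\label{ein}
\Ric_g+2f^{-1}\nabla_g^2f=c\,g,\qquad c=\frac f4+\frac{\tr_g\nabla_g^2f}{2f}.
\end{equation}
In particular $\nabla_g^2f$ is $J$-invariant. Hence
\[
\xi=J\nabla_g f
\]
is a holomorphic Killing field of $g$. It preserves $f$, and therefore also $h$.

\medskip

On a K\"ahler surface, $\omega$ is an eigenform of the self-dual Weyl operator with eigenvalue one sixth of the scalar curvature, and the other two eigenvalues are equal. After rescaling,
\begin{equation}\label{weyl}
W_h^+\omega=\tfrac16f^3\,\omega .
\end{equation}
We shall also need that
\begin{equation}\label{coh}
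H^1(M,\mathcal O)=0\quad\mbox{and}\quad H^1(M,T^{1,0}M)=0 .
\end{equation}
The first holds because $M$ is simply connected. The second is the well-known rigidity of these surfaces: $h^2(T^{1,0}M)=0$, while $h^0(T^{1,0}M)$ and $\chi(T^{1,0}M)$ both equal $8-2b_-$.

\subsection{The gradient of the action}\label{S:grad}

For a metric $\tilde h$ with volume $V$, scalar curvature $s$ and mean scalar curvature $\bar s$, the normalized Einstein--Hilbert action and its $L^2$ gradient are
\[
\E(\tilde h)=V^{-1/2}\int s\,dv,\qquad
\gradient\E=-V^{-1/2}\left(\Ric_0-\tfrac14(s-\bar s)\tilde h\right).
\]
Let $\delta=-\mathrm{div}_h$, let $\delta^*$ be its adjoint on symmetric tensors, and let
\[
\Delta_L=\nabla^*\nabla+2\lambda-2\mathring R
\]
be the Lichnerowicz Laplacian of $h$. Along $h+t\gamma$ with $\tr_h\gamma=0$, the derivatives at $t=0$ are \cite[1.174]{Besse}
\begin{equation}\label{lin}
\Ric'=\tfrac12\Delta_L\gamma-\delta^*\delta\gamma,\qquad s'=\delta\delta\gamma .
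\end{equation}
A symmetric tensor $\gamma$ is {\em transverse traceless} (TT) if $\tr_h\gamma=0$ and $\delta\gamma=0$. For such tensors $s'=\bar s'=0$, and
\begin{equation}\label{hessE}
\Ric_0'=\tfrac12(\Delta_L-2\lambda)\gamma,\qquad
\E''=-\tfrac12V^{-1/2}\la(\Delta_L-2\lambda)\gamma,\gamma\ra_{L^2(h)} .
\end{equation}
The {\em unstable modes} of $h$ are the TT eigentensors of $\Delta_L$ with eigenvalue less than $2\lambda$.

\subsection{A relation between the two functionals}

The Gauss--Bonnet formula
\[
32\pi^2\chi(M)=\int\left(|W|^2-2|\Ric_0|^2+\tfrac16s^2\right)dv
\]
and the identity $\int s^2\,dv=\E^2+\|s-\bar s\|_{L^2}^2$ give
\begin{equation}\label{rel}
\W=32\pi^2\chi(M)+2\|\Ric_0\|_{L^2}^2-\tfrac16\|s-\bar s\|_{L^2}^2-\tfrac16\E^2 .
\end{equation}
The two middle terms form a quadratic expression in $\gradient\E$. On metrics of unit volume and constant scalar curvature, \eqref{rel} reads
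\[
\W=32\pi^2\chi(M)+2\|\gradient\E\|_{L^2}^2-\tfrac16\E^2 .
\]
This is the counterpart of the entropy-information relation used in \cite{MS}. It shows at once that $h$ is a critical point of $\W$.

\subsection{Linearization}\label{S:lin}

We differentiate \eqref{rel} twice along $h+t\gamma$, where $\gamma$ is TT. At $t=0$ the quantities $\Ric_0$, $s-\bar s$ and $\E'$ vanish, and $\E=4\lambda V^{1/2}$. Hence \eqref{hessE} yields
\[
\W''=\|(\Delta_L-2\lambda)\gamma\|_{L^2(h)}^2+\tfrac23\lambda\la(\Delta_L-2\lambda)\gamma,\gamma\ra_{L^2(h)} .
\]
In other words, $\W''=\la\Ha_\W\gamma,\gamma\ra_{L^2(h)}$, where the {\em Weyl Hessian} is
\begin{equation}\label{hessW}
\Ha_\W=(\Delta_L-2\lambda)\left(\Delta_L-\tfrac43\lambda\right).
\end{equation}

\section{Spectral analysis}

Let $\K X=\frac12(\Lie_Xh)_0$ be the conformal Killing operator. Its adjoint is $\delta$, and $\delta\K$ is elliptic. Thus every smooth trace-free symmetric tensor splits $L^2(h)$-orthogonally as
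\[
\gamma=\gamma^T+\K X,\qquad \gamma^T\mbox{ TT}.
\]
Because $h$ is Einstein, $\Delta_L\K=\K\Delta_H$, where $\Delta_H$ is the Hodge Laplacian on vector fields. So the elliptic self-adjoint operator $\Delta_L$ preserves both summands. Its restriction to TT tensors has an orthonormal basis of smooth eigentensors, with eigenvalues
\[
\nu_1\le\nu_2\le\cdots\to\infty .
\]

\subsection{Main results}\label{S:main}

\begin{theorem}\label{T1}
Let $h$ be the Page metric ($b_-=1$) or the Chen--LeBrun--Weber metric ($b_-=2$). Then
\[
\nu_{b_-}<\tfrac43\lambda\quad\mbox{and}\quad \nu_{b_-+1}>2\lambda .
\]
Thus $h$ has exactly $b_-$ linearly independent unstable modes. They are invariant under the identity component of the isometry group. The eigenvalues of $\Ha_\W$ on TT tensors are
\[
\mu_j=(\nu_j-2\lambda)\left(\nu_j-\tfrac43\lambda\right),
\]
and all of them are positive.
\end{theorem}

\begin{theorem}\label{T2}
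Let $h$ be as above and $0<a<1$. There are $\varepsilon,c_0>0$ with the following property. If $\tilde h$ is a smooth metric with $\|\tilde h-h\|_{C^{1,a}}<\varepsilon$, then a diffeomorphic image of $\tilde h$ is conformal to $h+\gamma$ for a TT tensor $\gamma$, and
\[
\W(\tilde h)\ \ge\ \W(h)+c_0\|\gamma\|_{H^2}^2 .
\]
If $\W(\tilde h)=\W(h)$, or if $\tilde h$ is Bach-flat, then $\gamma=0$.
\end{theorem}

Theorem \ref{T2} assumes no bound on the curvature of $\tilde h$. Together with the results of \cite{Gur,L12} quoted above, it shows that {\em every Hermitian Einstein metric with positive Einstein constant on a compact complex surface is a local minimizer of the Weyl functional.}

\medskip

The unstable modes of $\E$ are stable for $\W$, because both factors in \eqref{hessW} are negative on them. Theorem \ref{T1} also shows that $2\lambda$ is not a TT eigenvalue, so that $h$ is infinitesimally rigid as an Einstein metric. This consequence is not new; see {\sc Andersson \& Araneda} \cite{AA}.

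\subsection{Dependence on the gauge}\label{S:gauge}

It is convenient to test with trace-free tensors that are not transverse. We introduce two quadratic forms, with all norms taken in $L^2(h)$:
\begin{align*}
P(\gamma)&=\la(\Delta_L-\tfrac43\lambda)\gamma,\gamma\ra-\tfrac43\|\delta\gamma\|^2,\\
Q(\gamma)&=\la(\Delta_L-2\lambda)\gamma,\gamma\ra-2\|\delta\gamma\|^2 .
\end{align*}

\begin{lemma}\label{L:gauge}
Every smooth trace-free $\gamma$ satisfies
\[
P(\gamma^T)\le P(\gamma)\quad\mbox{and}\quad Q(\gamma^T)\ge Q(\gamma).
\]
If $Q(\gamma^T)=Q(\gamma)$, then $\gamma$ is orthogonal to $\K\nabla_hu$ for every function $u$.
\end{lemma}

\begin{proof}
Write $\gamma=\gamma^T+\K X$, and expand $X$ in orthogonal eigenfields of $\Delta_H$, each of which is divergence-free or a gradient. Let $Y$ be one of them and $\kappa>0$ its eigenvalue. The Ricci identity gives $\delta\K Y=pY^\flat$, where
\[
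p=\tfrac12(\kappa-2\lambda)\ \mbox{ if $\mathrm{div}\,Y=0$},\qquad
p=\tfrac34\left(\kappa-\tfrac43\lambda\right)\ \mbox{ if $Y$ is a gradient}.
\]
Consequently $\gamma^T$ and the tensors $\K Y$ are mutually orthogonal for $P$, for $Q$ and in $L^2$. Moreover $\|\delta\K Y\|^2=p\|\K Y\|^2$ and $\Delta_L\K Y=\kappa\K Y$. In the divergence-free case we obtain
\[
P(\K Y)=\tfrac\kappa3\|\K Y\|^2,\qquad Q(\K Y)=0,
\]
and in the gradient case
\[
P(\K Y)=0,\qquad Q(\K Y)=-\tfrac\kappa2\|\K Y\|^2 .
\]
Summation proves all the assertions.
\end{proof}

\subsection{The eigenvalues below $\frac43\lambda$}\label{S:lower}

Let $\mathbf H^-$ be the space of anti-self-dual harmonic two-forms. It has dimension $b_-$ and is the same for $g$ and $h$. The use of these forms to build test tensors is due to {\sc Biquard \& Ozuche} \cite{BO}. We give the computation in full, since we need the threshold $\frac43\lambda$.

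\begin{prop}\label{P:lower}
We have $\nu_{b_-}<\frac43\lambda$.
\end{prop}

\begin{proof}
In this proof, norms and derivatives refer to $h$ unless stated otherwise. Let $0\ne\alpha\in\mathbf H^-$. Anti-self-dual forms are primitive of type $(1,1)$, so
\[
\gamma=f^{-1}\alpha(J\cdot,\cdot)
\]
is symmetric and trace-free. Composition of skew endomorphisms identifies $\Lambda^+\otimes\Lambda^-$ with the bundle of trace-free symmetric tensors, by a parallel homothety. Up to a constant factor, $\gamma$ corresponds to $\beta\otimes\alpha$, where $\beta=f^{-1}\hat\omega$ and $\hat\omega=h(J\cdot,\cdot)$. On an Einstein four-manifold, $\mathring R$ acts on this bundle as $W^+\otimes1+1\otimes W^--\frac\lambda3$. Therefore
\[
\Delta_L=\nabla^*\nabla+\tfrac83\lambda-2W^+\otimes1-1\otimes2W^- .
\]
We have
\[
|\nabla(\beta\otimes\alpha)|^2=|\nabla\beta|^2|\alpha|^2+|\beta|^2|\nabla\alpha|^2+\tfrac12\la d|\beta|^2,d|\alpha|^2\ra .
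\]
We integrate the last term by parts and use the Bochner formula
\[
\tfrac12\tr\nabla^2|\alpha|^2=|\nabla\alpha|^2-2\la W^-\alpha,\alpha\ra+\tfrac43\lambda|\alpha|^2 .
\]
The terms containing $\nabla\alpha$ and $W^-$ cancel, and we are left with
\begin{equation}\label{low1}
\la(\Delta_L-\tfrac43\lambda)\gamma,\gamma\ra_{L^2}=\int\frac{|\nabla\beta|^2-2\la W^+\beta,\beta\ra}{|\beta|^2}\,|\gamma|^2\,dv_h .
\end{equation}

Put $\theta=d\log f$. Since $J$ is parallel for $g=f^2h$, the formula for the conformal change of the connection shows that $\nabla_X\hat\omega=0$ for $X$ in the complex line of $\theta^\sharp$, and that $|\nabla_X\hat\omega|^2=2|\theta|^2|X|^2$ for $X$ orthogonal to it. As $|\hat\omega|^2=2$, this gives $|\nabla\hat\omega|^2=2|\theta|^2|\hat\omega|^2$ and $|\nabla\beta|^2=3|\theta|^2|\beta|^2$. By \eqref{weyl}, the quotient in \eqref{low1} equals $3|\theta|^2-\frac13f^3$.

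\medskip

The tensor $\alpha(J\cdot,\cdot)$ is divergence-free for $g$. By the conformal covariance of the divergence, $f^2\alpha(J\cdot,\cdot)=f^3\gamma$ is divergence-free for $h$. Hence $\delta\gamma=3\gamma(\theta^\sharp,\cdot)$. At each point $\gamma$ is a multiple of an orthogonal map, so $|\delta\gamma|^2=\frac94|\theta|^2|\gamma|^2$. With Lemma \ref{L:gauge} we conclude that
\[
P(\gamma^T)\le P(\gamma)=-\frac13\int f^3|\gamma|^2\,dv_h<0 .
\]
Thus $\alpha\mapsto\gamma^T$ is injective, and $\Delta_L-\frac43\lambda$ is negative definite on its image. The min-max principle finishes the proof.
\end{proof}

\subsection{The eigenvalues up to $2\lambda$}\label{S:upper}

In this subsection and in the appendix, norms, derivatives and integrals refer to the K\"ahler metric $g$ unless stated otherwise. Components are taken in a unitary frame $e_1,e_2$ of $T^{1,0}M$, and repeated indices are summed. Indices after a comma denote covariant derivatives, as do all indices on scalar functions.

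\medskip

As in {\sc Koiso}'s analysis of K\"ahler--Einstein metrics \cite{Koiso}, we split a real trace-free symmetric tensor $H$ into a $J$-invariant part $H^{\rm inv}$ and an anti-invariant part $B+\bar B$. Here $B=(B_{jl})$ is a section of $S^2\Lambda^{1,0}$, with norm $|B|^2=\sum|B_{jl}|^2$. The invariant part is encoded by the anti-self-dual form $\Pi H=H^{\rm inv}(J\cdot,\cdot)$. We set
\[
\gamma_B=f^{-2}(B+\bar B).
\]
Consider the complex
\[
C^\infty(M,\mathbf C)\xrightarrow{\ \D\ }\Gamma(S^2\Lambda^{1,0})\xrightarrow{\ \partial\ }\Gamma(\Lambda^{2,0}\otimes\Lambda^{1,0}),
\]
given by $(\D\chi)_{jl}=\chi_{jl}$ and $(\partial B)_j=B_{2j,1}-B_{1j,2}$. We trivialize $\Lambda^{2,0}$ locally by the unit section $e^1\wedge e^2$. Let $T$ be the formal adjoint of $\partial$, and let
\[
\Nn=-i\Lie_\xi .
\]
A section has {\em weight} $k$ if it is annihilated by $\Nn-k$. The operator $\Nn$ commutes with $\D$, $\partial$, $T$ and multiplication by $f$. It is symmetric in $L^2(f^qdv_g)$ for every $q$. Hence weights are real, and sections of different weights are orthogonal in each of these spaces.

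\medskip

The next three lemmas are proved in the appendix.

\begin{lemma}\label{L:Q}
For every smooth $B$,
\[
\tfrac14Q(\gamma_B)=\int f^{-2}|\partial B|^2-\int f^{-3}\la\Nn B,B\ra .
\]
\end{lemma}

\begin{lemma}\label{L:hodge}
Every smooth $B$ of weight $k$ can be written as $B=\D\chi+f^3T\psi$, with $\chi$ and $\psi$ smooth and of weight $k$.
\end{lemma}

\begin{lemma}\label{L:bochner}
Every smooth section $\psi$ of $\Lambda^{2,0}\otimes\Lambda^{1,0}$ satisfies
\[
\int f^3|T\psi|^2\ \ge\ \int f^2\la\Nn\psi,\psi\ra+\frac14\int f^4|\psi|^2 .
\]
\end{lemma}

By Lemma \ref{L:Q}, only positive weights can make $Q(\gamma_B)$ negative. Their $\D\chi$ components will be moved to negative weights by a Hamiltonian change of gauge. This is close in spirit to {\sc Calabi}'s treatment of the second variation at extremal metrics \cite{Cal}. The remaining components are controlled by Lemma \ref{L:bochner} and the duality argument of {\sc H\"ormander} \cite{Hor}.

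\begin{prop}\label{P:upper}
Let $U$ be the span of the TT eigentensors with eigenvalue at most $2\lambda$. The map $U\to\mathbf H^-$ that sends $\gamma$ to the harmonic part of $\Pi(f^2\gamma)$ is injective. In particular, $\nu_{b_-+1}>2\lambda$.
\end{prop}

\begin{proof}
Let $\gamma$ lie in the kernel $U_0$ of this map. Since $\gamma\in U$, we have $Q(\gamma)\le0$. We show that $\gamma=0$.

\medskip

{\em Step 1: Removing the $J$-invariant part.} For any vector field $X$ we have $2f^2\K X=(\Lie_Xg)_0$ and
\[
d(\iota_X\omega)=\Lie_X\omega=(\Lie_Xg)(J\cdot,\cdot)+g((\Lie_XJ)\cdot,\cdot).
\]
The last term is $J$-anti-invariant. Therefore
\begin{equation}\label{pi}
\Pi(2f^2\K X)=d^-(\iota_X\omega),
\end{equation}
where $d^-$ is the anti-self-dual part of $d$. By Hodge theory, $\Pi(f^2\gamma)=d^-\eta$ for some one-form $\eta$. We take the solution of least $L^2$ norm and define $X$ by $\iota_X\omega=\eta$. Then $\gamma-2\K X=\gamma_B$ for some $B$, and hence
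\begin{equation}\label{rep}
\gamma=(\gamma_B)^T .
\end{equation}
The map $\gamma\mapsto B$ is real linear and commutes with the flow of $\xi$. The space $U_0$ is finite-dimensional and invariant under this flow. So $B=\sum_kB_k$ is a finite sum of smooth sections $B_k$ of weight $k$.

\medskip

{\em Step 2: Hamiltonian gauge.} If $\chi$ is a real function and $X=J\nabla\chi$, then $\Lie_X\omega=0$. Thus $\Lie_Xg$ is $J$-anti-invariant, and its $(2,0)$-part is $-2i\D\chi$. It follows that \eqref{rep} is preserved when we add to $B$ the image under $\D$ of a purely imaginary function.

For each $k\ge0$, write $B_k=\D\chi_k+f^3T\psi_k$ as in Lemma \ref{L:hodge}. We add
\[
\D\Big(\sum_{k>0}(\bar\chi_k-\chi_k)-i\im\chi_0\Big)
\]
to $B$. Since $\bar\chi_k$ has weight $-k$, the new section is again a finite sum $\sum_kB_k$. After renaming $\re\chi_0$ as $\chi_0$, it satisfies
\[
B_k=f^3T\psi_k\quad\mbox{for }k>0,\qquad B_0=\D\chi_0+f^3T\psi_0\quad\mbox{with $\chi_0$ real}.
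\]

{\em Step 3: Positivity.} By Lemma \ref{L:Q} and orthogonality, $Q(\gamma_B)=4\sum_kq_k$, where
\[
q_k=\int f^{-2}|\partial B_k|^2-k\int f^{-3}|B_k|^2 .
\]
If $k<0$, then $q_k>0$ unless $B_k=0$. Next, $q_0\ge0$. If $q_0=0$, then $\partial(f^3T\psi_0)=0$, and pairing with $\psi_0$ gives $T\psi_0=0$.

Now let $k>0$ and $B_k\ne0$, and put
\[
m=\int f^{-3}|B_k|^2=\int f^3|T\psi_k|^2>0 .
\]
Lemma \ref{L:bochner} gives $k\int f^2|\psi_k|^2<m$. Since also $m=\int\la\partial B_k,\psi_k\ra$, the Cauchy--Schwarz inequality yields
\[
m^2\le\int f^{-2}|\partial B_k|^2\int f^2|\psi_k|^2<\frac mk\int f^{-2}|\partial B_k|^2 .
\]
Hence $q_k>0$. In summary, $Q(\gamma_B)\ge0$, and equality forces $B=\D\chi_0$.

\medskip

{\em Step 4: The case of equality.} By \eqref{rep} and Lemma \ref{L:gauge},
\[
0\ge Q(\gamma)\ge Q(\gamma_B)\ge0 .
\]
So $B=\D\chi_0$ with $\chi_0$ real, and $\gamma_B$ is orthogonal in $L^2(h)$ to $\K\nabla_hu$ for every real function $u$. We have $\nabla_hu=f^2\nabla u$, and $\D f=0$ by \eqref{ein}. The $(2,0)$-part of $f^2\K\nabla_hu$ is therefore
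\[
f^2u_{jl}+f(f_ju_l+f_lu_j)=f\,(\D(fu))_{jl} .
\]
Choosing $u=\chi_0/f$ and using $dv_h=f^{-4}dv_g$, we find
\[
0=\la\gamma_B,\K\nabla_hu\ra_{L^2(h)}=2\int f^{-3}|\D\chi_0|^2 .
\]
Thus $B=0$, and $\gamma=0$ by \eqref{rep}.
\end{proof}

\subsection{The spectrum of $\Ha_\W$ and local minimality}\label{S:proof}

\begin{proof}[Proof of Theorem \ref{T1}]
The two inequalities are Propositions \ref{P:lower} and \ref{P:upper}. By \eqref{hessW}, the eigenbasis of $\Delta_L$ diagonalizes $\Ha_\W$, with the stated eigenvalues $\mu_j$. Both factors of $\mu_j$ are negative for $j\le b_-$, and both are positive for $j>b_-$.

\medskip

By \eqref{weyl}, $\frac16f^3$ is the largest eigenvalue of $W_h^+$. It is simple, and its eigenline is spanned by $\omega$. Isometries in the identity component therefore preserve $f$, $g$ and $\omega$, so they commute with the injection $U\to\mathbf H^-$ of Proposition \ref{P:upper}. They act trivially on harmonic forms, and hence trivially on $U$.
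\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
We first fix the gauge. This is a conformal version of Ebin's slice theorem, of the kind used in \cite{GV}. For a small vector field $X$, let $\Phi=\exp^h(X)$ and $h_X=\Phi^*h$, and set
\[
\Gamma=\frac{4\tilde h}{\tr_{h_X}\tilde h}-h_X,\qquad G(X,\tilde h)=\delta_{h_X}\Gamma .
\]
The tensor $\Gamma$ is trace-free for $h_X$. The expression $G$ is a smooth function of the $2$-jet of $X$ and the $1$-jet of $\tilde h$. It therefore defines a smooth map $C^{2,a}\times C^{1,a}\to C^{0,a}$ near $(0,h)$. We have $G(0,h)=0$, and the derivative in $X$ at this point is $-2\delta\K$. This operator is elliptic and self-adjoint, and its kernel is the finite-dimensional space $\mathfrak c$ of conformal Killing fields.

By the implicit function theorem, for $\tilde h$ near $h$ there are small $X\perp\mathfrak c$ and $Z\in\mathfrak c$ with $G(X,\tilde h)=Z^\flat$. The field $\Phi^*Z$ is conformal Killing for $h_X$, so an integration by parts gives
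\[
\int Z^\flat(\Phi^*Z)\,dv_{h_X}=0 .
\]
For small $X$ the left side is at least $\frac12\|Z\|_{L^2(h)}^2$, because $\mathfrak c$ is finite-dimensional. Hence $Z=0$. The equation $G(X,\tilde h)=0$ is a quasilinear elliptic system with smooth coefficients, so $X$ is smooth. Now $\gamma=\Phi_*\Gamma$ is TT for $h$, the metric $h+\gamma$ is conformal to $\Phi_*\tilde h$, and $\|\gamma\|_{C^1}\to0$ as $\varepsilon\to0$.

\medskip

Since $\mu_j>0$ and $\nu_j\to\infty$, we have $\inf_j\mu_j/(1+\nu_j^2)>0$. The elliptic estimate for $\Delta_L$ then gives a constant $c_1>0$ such that
\[
\la\Ha_\W\gamma,\gamma\ra_{L^2(h)}\ge c_1\|\gamma\|_{H^2}^2 .
\]
Let $\phi(t)=\W(h+t\gamma)$. The integrand of $\W(h+\gamma)$ is a quadratic polynomial in $\nabla^2\gamma$, whose coefficients are smooth functions of the base point and of $(\gamma,\nabla\gamma)$. Thus
\[
|\phi'''(t)|\le C\|\gamma\|_{C^1}\|\gamma\|_{H^2}^2\quad\mbox{for }0\le t\le1 .
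\]
Moreover $\phi'(0)=0$ and $\phi''(0)=\la\Ha_\W\gamma,\gamma\ra_{L^2(h)}$. For small $\varepsilon$, it follows that $\phi''\ge\frac12c_1\|\gamma\|_{H^2}^2$ on $[0,1]$. Therefore
\[
\W(\tilde h)-\W(h)=\phi(1)-\phi(0)\ge\tfrac14c_1\|\gamma\|_{H^2}^2,\qquad \phi'(1)\ge\tfrac12c_1\|\gamma\|_{H^2}^2 .
\]
The first inequality is the asserted estimate. If $\tilde h$ is Bach-flat, then so is $h+\gamma$. In that case $\phi'(1)=0$, and the second inequality gives $\gamma=0$.
\end{proof}

\section*{Appendix: Weighted Bochner formulas on the K\"ahler surface}

We keep the conventions of Subsection \ref{S:upper}. We write $\nabla'$ and $\nabla''$ for the $(1,0)$- and $(0,1)$-parts of $\nabla$. The curvature is normalized so that
\[
[\nabla_{\bar m},\nabla_l]\zeta_j=R_{l\bar mj\bar p}\zeta_p
\]
on $(1,0)$-forms, with $R_{m\bar mj\bar p}=R_{j\bar p}$ and $R_{j\bar j}=f/2$. On $\Lambda^{2,0}$ this commutator is multiplication by $R_{l\bar m}$. Equation \eqref{ein} reads
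\begin{equation}\label{ein2}
f_{jl}=0,\qquad R_{j\bar l}+\frac2ff_{j\bar l}=c\,\delta_{jl},\qquad c=\frac f4+\frac{f_{m\bar m}}f .
\end{equation}
Put $\mathcal X=f_{\bar m}\nabla_m-f_m\nabla_{\bar m}=-i\nabla_\xi$. Comparing the Lie derivative with the covariant derivative gives
\begin{align}
(\Nn B)_{jl}&=\mathcal XB_{jl}+f_{j\bar p}B_{pl}+f_{l\bar p}B_{jp},\label{NB}\\
(\Nn\varphi)_j&=\mathcal X\varphi_j+f_{j\bar p}\varphi_p+f_{m\bar m}\varphi_j,\label{Nphi}
\end{align}
for sections $B$ of $S^2\Lambda^{1,0}$ and $\varphi$ of $\Lambda^{2,0}\otimes\Lambda^{1,0}$. For a section $\sigma$ of either bundle, two integrations by parts show that
\begin{equation}\label{BK}
\int f^{-q}\left(|\nabla''\sigma|^2-|\nabla'\sigma|^2\right)
=\int f^{-q}\la[\nabla_{\bar m},\nabla_m]\sigma,\sigma\ra-q\int f^{-q-1}\la\mathcal X\sigma,\sigma\ra .
\end{equation}
Finally, the adjoint of $\partial$ has components
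\[
(T\psi)_{11}=\psi_{1,\bar2},\quad (T\psi)_{22}=-\psi_{2,\bar1},\quad (T\psi)_{12}=\tfrac12(\psi_{2,\bar2}-\psi_{1,\bar1}),
\]
so that
\begin{equation}\label{Tnorm}
|T\psi|^2=|\nabla''\psi|^2-\tfrac12|\psi_{j,\bar j}|^2 .
\end{equation}

\begin{proof}[Proof of Lemma \ref{L:Q}]
Let $H=B+\bar B$ and $g_t=g+tH$, so that $f^{-2}g_t=h+t\gamma_B$. Put $E_t=\Ric_{g_t}+2f^{-1}\nabla_{g_t}^2f$, and let $E'$ be its derivative at $t=0$. By \eqref{lin}, \eqref{conf} and \eqref{ein},
\[
Q(\gamma_B)=2\la\Ric_0',\gamma_B\ra_{L^2(h)}=2\int f^{-2}\la E'-cH,H\ra .
\]
In a real orthonormal frame, with indices $p,q,r$, the variation of the connection is
\[
A_{rpq}=\tfrac12(\nabla_pH_{qr}+\nabla_qH_{pr}-\nabla_rH_{pq}).
\]
Since $H$ is trace-free,
\[
E'_{pq}=\nabla_rA_{rpq}-2f^{-1}f_rA_{rpq}=f^2\nabla_r(f^{-2}A_{rpq}).
\]
An integration by parts now gives
\[
Q(\gamma_B)=\int f^{-2}\left(|\nabla H|^2-2\nabla_pH_{qr}\nabla_rH_{pq}-2c|H|^2\right).
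\]
We have $|H|^2=2|B|^2$ and $|\nabla H|^2=2|\nabla'B|^2+2|\nabla''B|^2$. In a unitary frame, only triples of indices of the same type contribute to the middle term. Thus
\[
\nabla_pH_{qr}\nabla_rH_{pq}=2B_{jl,m}\overline{B_{jm,l}}=2|\nabla'B|^2-2|\partial B|^2,
\]
and so
\begin{equation}\label{Q1}
Q(\gamma_B)=\int f^{-2}\left(4|\partial B|^2+2|\nabla''B|^2-2|\nabla'B|^2-4c|B|^2\right).
\end{equation}
Moreover $[\nabla_{\bar m},\nabla_m]B_{jl}=R_{j\bar p}B_{pl}+R_{l\bar p}B_{jp}$. We apply \eqref{BK} with $q=2$ and insert \eqref{NB} and \eqref{ein2}. This yields
\[
\int f^{-2}\left(|\nabla''B|^2-|\nabla'B|^2\right)=2\int f^{-2}c|B|^2-2\int f^{-3}\la\Nn B,B\ra .
\]
Substitution into \eqref{Q1} proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:hodge}]
By \eqref{Tnorm}, the symbol of $T$ is injective. Hence $\partial f^3T$ is elliptic and self-adjoint, with kernel $\ker T$. As $\partial B\perp\ker T$, there is a unique smooth $\psi\perp\ker T$ with $\partial(f^3T\psi)=\partial B$.

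\medskip

Let $\tilde B=B-f^3T\psi$, so that $\partial\tilde B=0$. After complex conjugation and raising one index, $\tilde B$ becomes a $\bar\partial$-closed $(0,1)$-form with values in $T^{1,0}M$. By \eqref{coh} this form is exact, which means that $\tilde B_{jl}=\nabla_j\zeta_l$ for a $(1,0)$-form $\zeta$. The symmetry of $\tilde B$ says that $\zeta$ is $\partial$-closed. By \eqref{coh} again, $\zeta_l=\chi_l$ for a function $\chi$. Thus $\tilde B=\D\chi$, and $\chi$ is unique if we require $\chi\perp\ker\D$.

\medskip

The linear maps $B\mapsto\psi$ and $B\mapsto\chi$ so defined commute with the flow of $\xi$. Therefore they preserve weights.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:bochner}]
We put $\varphi=f^2\psi$ and
\[
D=\varphi_{j,\bar j},\qquad C=\varphi_{2,1}-\varphi_{1,2},
\]
and we prove the identity
\begin{equation}\label{key}
\int f^3|T\psi|^2=\int f^2\la\Nn\psi,\psi\ra+\frac14\int f^4|\psi|^2+\int f^{-1}\left(\tfrac12|D|^2+|C|^2\right).
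\end{equation}
Let $v_j=f_j/f$ and $\pi=\bar v_j\varphi_j$. We abbreviate the first-order terms by
\begin{align*}
x&=\re(\bar v_l\varphi_{j,l}\bar\varphi_j), & y&=\re(v_l\varphi_{j,\bar l}\bar\varphi_j),\\
z&=\re(D\bar\pi), & w&=\re(\bar v_j\varphi_{j,l}\bar\varphi_l),
\end{align*}
and the remaining terms by
\begin{align*}
\rho&=R_{j\bar l}\varphi_l\bar\varphi_j, & F&=f^{-1}f_{j\bar l}\varphi_l\bar\varphi_j,\\
\tau&=f^{-1}f_{m\bar m}|\varphi|^2, & n&=f^{-1}\re\la\Nn\varphi,\varphi\ra .
\end{align*}
The sign $\equiv$ will mean equality after integration against $f^{-1}dv_g$. Integration by parts takes the form $\nabla_lZ_{\bar l}\equiv v_lZ_{\bar l}$, together with its complex conjugate.

\medskip

The commutation rules give
\[
[\nabla_{\bar m},\nabla_m]\varphi_j=R_{j\bar p}\varphi_p+\tfrac f2\varphi_j,\qquad
[\nabla_{\bar j},\nabla_l]\varphi_j=2R_{l\bar p}\varphi_p .
\]
The first of these and \eqref{BK} with $q=1$ yield
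\[
|\nabla''\varphi|^2\equiv|\nabla'\varphi|^2+\rho+\tfrac f2|\varphi|^2+y-x .
\]
The second and two integrations by parts yield
\[
|D|^2\equiv-\re(\bar\varphi_l\nabla_lD)+z\equiv\varphi_{j,l}\overline{\varphi_{l,j}}+2\rho+z-w .
\]
Since $|C|^2=|\nabla'\varphi|^2-\varphi_{j,l}\overline{\varphi_{l,j}}$, subtracting these relations gives
\begin{equation}\label{a1}
|\nabla''\varphi|^2\equiv|D|^2+|C|^2-\rho+\tfrac f2|\varphi|^2+y-x-z+w .
\end{equation}
Next we integrate by parts with $Z_{\bar l}=\pi\bar\varphi_l$ and with $Z_{\bar l}=\bar v_l|\varphi|^2$, using $\nabla_l\bar v_j=f^{-1}f_{l\bar j}-v_l\bar v_j$. We obtain
\begin{equation}\label{a2}
z+w\equiv2|\pi|^2-F,\qquad x+y\equiv2|v|^2|\varphi|^2-\tau .
\end{equation}
Finally, \eqref{Nphi} and \eqref{ein2} give the pointwise identities
\begin{equation}\label{a3}
x-y=n-F-\tau,\qquad \rho+2F=\tfrac f4|\varphi|^2+\tau .
\end{equation}

We now combine these facts. Since $f^2\psi_{j,\bar l}=\varphi_{j,\bar l}-2\bar v_l\varphi_j$, formula \eqref{Tnorm} becomes
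\[
f^4|T\psi|^2=|\nabla''\varphi|^2-4y+4|v|^2|\varphi|^2-\tfrac12|D|^2+2z-2|\pi|^2 .
\]
Inserting \eqref{a1}, and then \eqref{a2} and \eqref{a3}, we find
\begin{align*}
f^4|T\psi|^2&\equiv\tfrac12|D|^2+|C|^2-\rho+\tfrac f2|\varphi|^2+(x-y)\\
&\qquad-2(x+y)+4|v|^2|\varphi|^2+(z+w)-2|\pi|^2\\
&\equiv\tfrac12|D|^2+|C|^2+n+\tfrac f2|\varphi|^2-\rho-2F+\tau\\
&=\tfrac12|D|^2+|C|^2+n+\tfrac f4|\varphi|^2 .
\end{align*}
As $\varphi=f^2\psi$ and $\Nn$ commutes with multiplication by $f$, this is \eqref{key}.
\end{proof}

\end{document}
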